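\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\hel}{\mathfrak h}
\newcommand{\mass}{\mathfrak m}

\begin{document}

\title[Convergence of the CR Yamabe flow]{Convergence of the CR Yamabe flow in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the CR Yamabe flow converges, for every initial contact form, on every compact strictly pseudoconvex CR manifold of real dimension $2n+1\geq 5$. The main step is a CR positive mass theorem which holds for all $n\geq 2$ and requires neither sphericity nor a spin structure. It also implies that the sphere is the only such manifold whose CR Yamabe constant is maximal.
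\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold of dimension at least three, every conformal class contains a metric of constant scalar curvature. This is the solution of the Yamabe problem by Yamabe, Trudinger, Aubin and Schoen; see \cite{LP}. Hamilton proposed to reach such a metric by means of the Yamabe flow. After work of Chow \cite{Chow}, Ye \cite{Ye} and Schwetlick and Struwe \cite{SS}, Brendle \cite{B1,B2} proved convergence for arbitrary initial metrics, with the positive mass theorem as the global input.

Now let $(M,\theta_0)$ be a compact connected strictly pseudoconvex CR manifold of real dimension $2n+1$. A contact form of constant Webster scalar curvature exists by the work of Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{G} and Gamara and Yacoub \cite{GY}. The corresponding evolution equation is the CR Yamabe flow
\begin{equation}\label{flow}
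\frac{\partial}{\partial t}\theta(t)=-(R_{\theta(t)}-r_{\theta(t)})\theta(t),\qquad \theta(0)=\theta_0,
\end{equation}
in which $r_{\theta}$ denotes the mean of the Webster scalar curvature $R_\theta$. It converges when the CR Yamabe constant $Y(M)$ is negative (Zhang \cite{Z}) or zero (Sheng and Wang \cite{SW}). When $Y(M)>0$, Ho \cite{Ho} proved that the flow exists for all time, and that it converges if $M$ is the sphere.

For other manifolds with $Y(M)>0$, the general convergence theorem available so far is that of Ho, Sheng and Wang \cite{HSW}. It covers two situations. In the first, $n=1$ and the CR Paneitz operator is nonnegative; by Takeuchi \cite{T} this holds whenever $M$ is embeddable. In the second, $n\geq 2$ and $M$ is spherical, with an additional integrability condition $s(M)<1$ when $n=2$. In the opposite direction, Afeltra, Ho and Pinamonti \cite{AHP} recently found solutions which do not converge on the Rossi spheres. These are three-dimensional and not embeddable.

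We remove all hypotheses on the CR structure when $n\geq 2$.

\begin{theorem}\label{main}
Let $(M,\theta_0)$ be a compact connected strictly pseudoconvex CR manifold of real dimension $2n+1\geq 5$ with $Y(M)>0$. Then the solution of \eqref{flow} converges in $C^\infty$, as $t\to\infty$, to a contact form of constant Webster scalar curvature.
\end{theorem}

Together with the results just quoted for $n=1$ and for $Y(M)\leq 0$, this gives the following statement. Its embeddability hypothesis is automatic for $n\geq 2$ by \cite{BdM}, and cannot be omitted for $n=1$ by \cite{AHP}.

\begin{cor}
On a compact connected embeddable strictly pseudoconvex CR manifold, the CR Yamabe flow converges for every initial contact form.
\end{cor}

The hypotheses in \cite{HSW} come from the positive mass theorems used there. Such theorems were proved by Cheng, Malchiodi and Yang \cite{CMY} for $n=1$, and by Cheng, Chiu and Yang \cite{CCY} for spherical manifolds with $n\geq 3$, or with $n=2$ and $s(M)<1$. Cheng and Chiu \cite{CC} later treated spherical spin manifolds with $n=2$; see the survey \cite{C}. We prove a version without these restrictions. It concerns \emph{flat} normal charts, in which $M$ osculates the Heisenberg group through weight $n+2$. These charts and the mass are defined in section \ref{sec2}.

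\begin{theorem}\label{pmt}
Let $M$ be as in Theorem \ref{main}. In every flat normal chart the mass $\mass$ exists and is nonnegative. It is positive unless $M$ is CR equivalent to the sphere $S^{2n+1}$.
\end{theorem}

If $M$ is spherical near the centre of the chart, then $\mass$ is the usual constant term in the expansion of the Green function. Our test function estimates also give the next result. It was known for nonspherical manifolds \cite{JL3} and in the cases covered by \cite{CCY,CC}. It completes the answer, for $n\geq 2$, to a question recalled in \cite[Section 3]{CT}.

\begin{cor}\label{strict}
Let $M$ be a compact connected strictly pseudoconvex CR manifold of dimension $2n+1\geq5$. Then $Y(M)<Y(S^{2n+1})$ unless $M$ is CR equivalent to $S^{2n+1}$. In particular, the CR Yamabe functional always attains its infimum.
\end{cor}

Let us describe the proof. The manifold $M$ bounds a K\"ahler domain. Using the $\bar\partial$-Neumann problem and the Hodge--Riemann relations on this domain, we show that
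\[
\int_M\big(|\nabla'\phi|^2+R_\theta|\phi|^2\big)dV_\theta\leq (n+1)\int_M|\nabla''\phi|^2dV_\theta
\]
for every $\partial_b$-exact $(n,0)$-form $\phi$. For $n=1$ this amounts to the nonnegativity of the Paneitz operator, and the idea of proving that fact in a filling is Takeuchi's \cite{T}. We then express the mass through exact forms with a pole, and show that their $\nabla''$-energy can be made arbitrarily small. This is modelled on the argument of \cite{CMY} in dimension three.

At points which are not flat we follow the strategy of Brendle \cite{B2}, and gain energy from the second variation at the sphere. That variation was studied in \cite{ACMY}; we derive it in the form that we need. The two effects are combined by comparing $M$ with a small deformation of the sphere which agrees with $M$ near the given point. The analysis of the flow is a shortened version of that in \cite{B1,HSW}.

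The sections are arranged as follows. Sections \ref{sec2} and \ref{sec3} collect notation and known facts. Section \ref{sec4} reduces Theorem \ref{main} to a gradient inequality, Proposition \ref{loj}. That inequality is proved in sections \ref{sec5} and \ref{sec6} with the help of a family of test functions. Section \ref{sec7} contains the proof of Theorem \ref{pmt}, and the test functions are constructed in section \ref{sec8}. The appendix proves the concentration-compactness theorem.

\section{Preliminaries and Notations}\label{sec2}

From now on $M$ is as in Theorem \ref{main}, and
\[
p=1+\tfrac2n\in(1,2],\qquad b_n=2+\tfrac2n,\qquad Y_*=Y(S^{2n+1}).
\]
The letters $c,C$ denote positive constants.

\subsection{Pseudohermitian structures}
We use the conventions of \cite{Lee}, always with unitary frames, and sum over repeated Greek indices. Thus $T$ is the Reeb field of $\theta$, $dV_\theta=\theta\wedge d\theta^n$, and
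\begin{equation}\label{structure}
\begin{gathered}
d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha},\qquad
d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+A_{\bar\alpha\bar\beta}\,\theta\wedge\theta^{\bar\beta},\\
d\omega_\alpha{}^\alpha\equiv R_{\beta\bar\gamma}\theta^\beta\wedge\theta^{\bar\gamma}\pmod\theta,\qquad R_\theta=R_{\alpha\bar\alpha}.
\end{gathered}
\end{equation}
Subscripts denote Tanaka--Webster derivatives, with $0$ standing for $T$. We put $\langle\nabla u,\nabla v\rangle=u_\alpha v_{\bar\alpha}+u_{\bar\alpha}v_\alpha$, $\Delta_bu=u_{\alpha\bar\alpha}+u_{\bar\alpha\alpha}$ and $L_\theta=-b_n\Delta_b+R_\theta$. If $\hat\theta=u^{2/n}\theta=e^\sigma\theta$, then
\begin{equation}\label{conf}
L_{\hat\theta}v=u^{-p}L_\theta(uv),\qquad R_{\hat\theta}=u^{-p}L_\theta u,\qquad
\hat A_{\alpha\beta}=A_{\alpha\beta}+i\sigma_{\alpha\beta}-i\sigma_\alpha\sigma_\beta,
\end{equation}
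where the last formula refers to the original frame.

Write $L=L_{\theta_0}$, and let $d$ be the Carnot--Carath\'eodory distance of $\theta_0$. Since $Y(M)>0$, the formula $\|u\|^2=\int_MuLu\,dV_{\theta_0}$ defines a Hilbert norm on the Folland--Stein space $S_1^2(M)\subset L^{p+1}(M)$. We set
\[
E(u)=\frac{\|u\|^2}{\|u\|_{L^{p+1}}^2},\qquad I(u)=\frac12\|u\|^2-\frac1{p+1}\int_M|u|^{p+1}dV_{\theta_0},
\]
so that $Y(M)=\inf E$. We freely use the subelliptic regularity theory of \cite{FS,JL1}. The Green function of $L$ is positive and comparable to $d^{-2n}$; see \cite{SC}.

\subsection{The Heisenberg group and the sphere}
On $\HH^n=\{y=(z,t)\}$ we use
\[
Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t,\qquad \Theta=dt+i(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha),\qquad \rho=(|z|^4+t^2)^{1/4},
\]
and the dilations $D_\lambda(z,t)=(\lambda z,\lambda^2t)$. The operator $L_\HH=L_\Theta$ has a fundamental solution $\Gamma$, which is a positive multiple of $\rho^{-2n}$. Let $U$ be the positive multiple of $(t^2+(1+|z|^2)^2)^{-n/2}$ which solves $L_\HH U=U^p$. For $\xi=(y_0,\lambda)\in\HH^n\times(0,\infty)$ put $U_\xi(y)=\lambda^{-n}U(D_{1/\lambda}(y_0^{-1}y))$. By Jerison and Lee \cite{JL2}, these \emph{bubbles} are the only positive solutions of $L_\HH v=v^p$ in $L^{p+1}$, and $\int U_\xi^{p+1}=Y_*^{n+1}$.

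Let $\theta_S$ be the standard contact form on $S^{2n+1}$ with scalar curvature $n(n+1)$. A Cayley transform identifies $(\HH^n\cup\{\infty\},U_\xi^{2/n}\Theta)$ with $(S^{2n+1},n(n+1)\theta_S)$. On the space $\mathcal H_{j,k}$ of spherical harmonics of bidegree $(j,k)$ we have \cite{F}
\begin{equation}\label{spec}
g_0=i(j-k)g,\qquad g_{\alpha\bar\alpha}=-j(k+n)g,\qquad -\Delta_bg=(2jk+n(j+k))g.
\end{equation}
Hence the eigenfunctions of $L_\HH v=\lambda U_\xi^{p-1}v$ with $\lambda\leq p$ span a space $K_\xi$ which has $U_\xi$ and its $2n+2$ derivatives with respect to $\xi$ as a basis.

\subsection{Normal charts}
For a real function $h(z,t)$ we parametrize the hypersurface $\{\IM w=|z|^2+h(z,\RE w)\}\subset\CC^{n+1}$ by $(z,t)$, where $t=\RE w$. Its CR structure is spanned by the fields $Z^h_\alpha$ below, and $\Theta_h$ is a contact form for it:
\begin{equation}\label{graph}
Z^h_\alpha=Z_\alpha+\frac{iZ_\alpha h}{1-ih_t}\partial_t,\qquad
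\Theta_h=\Theta+i(\bar Z_\alpha h\,d\bar z_\alpha-Z_\alpha h\,dz_\alpha)+h_t\,dh .
\end{equation}
We write $L_h$, $dV_h$ and $E_h$ for the operator, the volume form and the Yamabe quotient of $\Theta_h$.

Given positive functions $\ell$ and $F$, the notation $f=O_\ell(F)$ means that $|X_1\cdots X_jf|\leq C_j\ell^{-j}F$ for all $j\geq0$ and all $X_i\in\{Z_\alpha,\bar Z_\alpha\}$. The formulas \eqref{graph} contain only left-invariant derivatives of $h$, and they are homogeneous when $h$ is given weight two. Translating a point to the origin and dilating by $1/\ell$, we therefore obtain the following rule. If $h=O_\ell(\ell^2\varpi)$ with $\varpi$ small and $f=O_\ell(F)$, then for $0\leq s\leq1$ and $j\geq0$
\begin{equation}\label{scaling}
\partial_s^j(L_{sh}f)=O_\ell(\varpi^j\ell^{-2}F),\qquad \partial_s^j(dV_{sh}/dV_\Theta)=O_\ell(\varpi^j).
\end{equation}
The analogous bounds hold for the connection.

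Since $n\geq2$, $M$ is embeddable \cite{BdM}. By \cite{HL} and \cite[Theorem 8.1]{Lem}, it is then the boundary of a strictly pseudoconvex domain $\Omega$ in a complex projective manifold. We fix such a domain and a K\"ahler form $\omega$ near $\overline\Omega$.

A \emph{normal chart} at $x\in M$ is a system of coordinates $(z,w)$ on a neighbourhood of $x$ in $\overline\Omega$, centred at $x$, smooth up to $M$ and holomorphic in $\Omega$, in which
\[
\overline\Omega=\{\IM w\geq|z|^2+h(z,\RE w)\},\qquad h=h_2+\dots+h_n+O(\rho^{n+3}),
\]
and $\Theta_h=\theta_0$ at $x$. Here $h_l$ is a polynomial of weight $l+2$ in Chern--Moser normal form. This means that its components $h^{j,k}$ of bidegree $(j,k)$ in $(z,\bar z)$ vanish unless $j,k\geq2$, and that
\begin{equation}\label{CM}
\triangle h^{2,2}=\triangle^2h^{3,2}=\triangle^2h^{2,3}=\triangle^3h^{3,3}=0,\qquad \triangle=\partial_{z_\alpha}\partial_{\bar z_\alpha}.
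\end{equation}
Normal charts exist by \cite{CM}. They are obtained by polynomial changes of coordinates whose coefficients depend smoothly on a finite jet of $M$. So if $x_\nu\to x$, we can choose normal charts at $x_\nu$ which converge in $C^\infty$ to one at $x$. In a normal chart $\rho$ is comparable to $d(x,\cdot)$. We call the chart \emph{flat} if $h_2=\dots=h_n=0$.

\subsection{The mass}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Given a normal chart and a small $\delta>0$, put $h^\delta=\chi(\rho/\delta)h$. Let $M_\delta=\HH^n\cup\{\infty\}$ be the closure of the graph of $h^\delta$ in $\CC\mathbb P^{n+1}$. It agrees with $M$ on $\{\rho<\delta\}$. After a dilation by $1/\delta$ it is $O(\delta^2)$-close to the standard quadric in $C^\infty$. Hence $M_\delta$ is strictly pseudoconvex and $Y(M_\delta)>0$.

Choose a contact form $\theta$ on $M$ which equals $\Theta_h$ on a fixed neighbourhood of $x$, and let $G$ be the Green function of $L_\theta$ with pole $x$. Let $G^\delta$ be the Green function of $M_\delta$ with pole $0$, expressed in the contact form $\Theta_{h^\delta}$; it is $O(\rho^{-2n})$ at infinity. By hypoellipticity $G-G^\delta$ is smooth on $\{\rho<\delta\}$. We define
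\begin{equation}\label{mdelta}
\mass_\delta=(G-G^\delta)(x),\qquad\text{and, for a flat chart,}\quad \mass=\lim_{\delta\to0}\mass_\delta .
\end{equation}
If $M$ is spherical near $x$, Lewy's extension theorem provides a chart with $h=0$, and then $G=\Gamma+\mass+O(\rho)$.

\section{The CR Yamabe flow}\label{sec3}

Scale $\theta_0$ to have volume one and write $\theta(t)=u(t)^{2/n}\theta_0$, $R=R_{\theta(t)}$ and $r=r_{\theta(t)}$. Then
\begin{equation}\label{ueq}
\partial_tu=-\frac n2(R-r)u,\qquad Lu=Ru^p .
\end{equation}
The following facts were proved by Ho \cite{Ho} for every $M$ with $Y(M)>0$; see also \cite[Section 3]{HSW}. The solution exists for all $t\geq0$, the volume remains one, and
\begin{equation}\label{rdot}
\frac{dr}{dt}=-n\int_M(R-r)^2dV_{\theta(t)} .
\end{equation}
Thus $r$ decreases to a limit $r_\infty\geq Y(M)$. Moreover,
\begin{equation}\label{Lq}
\lim_{t\to\infty}\int_M|R-r_\infty|^qdV_{\theta(t)}=0\qquad\text{for }1<q<n+2 .
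\end{equation}
Convergence on the sphere is also proved in \cite{Ho}. In sections \ref{sec4}--\ref{sec6}, section \ref{sec8} and the appendix we therefore assume that $M$ is not CR equivalent to $S^{2n+1}$.

\section{Proof of the main result assuming Proposition \ref{loj}}\label{sec4}

\begin{prop}\label{loj}
Let $u_\nu\geq0$ be a bounded sequence in $S_1^2(M)$ with $I(u_\nu)\to I_\infty$ and $\|I'(u_\nu)\|\to0$. Then there are $\gamma\in(0,1)$ and $C$ such that, along a subsequence,
\[
I(u_\nu)-I_\infty\leq C\|I'(u_\nu)\|^{1+\gamma}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We argue as in \cite[Section 3]{B1} and \cite[Section 4]{HSW}. Let $|\cdot|_t$ be the norm of $L^2(dV_{\theta(t)})$. The function $\tilde u=r_\infty^{n/2}u(t)$ satisfies
\[
I(\tilde u)=\tfrac12r_\infty^n(r-r_\infty)+\text{const},\qquad \|I'(\tilde u)\|\leq C|R-r_\infty|_t\to0 .
\]
There is $\gamma\in(0,1)$ with $r-r_\infty\leq|R-r_\infty|_t^{1+\gamma}$ for all large $t$. Otherwise the opposite inequality would hold with exponent $1+1/\nu$ at times $t_\nu\to\infty$, contrary to Proposition \ref{loj}. Since $|R-r_\infty|_t\leq|R-r|_t+(r-r_\infty)$, it follows that $r-r_\infty\leq C|R-r|_t^{1+\gamma}$ for large $t$. Unless the flow becomes stationary, \eqref{rdot} now gives
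\[
-\frac d{dt}(r-r_\infty)^{\frac\gamma{1+\gamma}}\geq c\,|R-r|_t .
\]
Hence $\int_0^\infty|R-r|_t\,dt<\infty$. By \eqref{ueq}, $u(t)^{(p+1)/2}$ converges in $L^2$. So $u(t)$ converges in $L^{p+1}$ to some $u_\infty$ of norm one.

By \eqref{Lq} with $q=n+1$, the potential in the equation $Lu=(Ru^{2/n})u$ converges in $L^{n+1}$. Its part above a sufficiently high level is therefore uniformly small in $L^{n+1}$. The Brezis--Kato argument, which tests the equation with powers of $u$ and absorbs this part by the Sobolev inequality, bounds $u(t)$ in $L^s$ for every $s<\infty$.

Fix $q\in(n+1,n+2)$. H\"older's inequality and \eqref{Lq}, with an exponent larger than $q$, show that $Lu(t)$ is bounded in $L^q$. Thus $u(t)$ is bounded in a H\"older space and converges uniformly. The limit solves $Lu_\infty=r_\infty u_\infty^p$, so it is smooth and positive. Consequently $c\leq u(t)\leq C$, and $\partial_tu$ is bounded in $L^q$. This gives a uniform parabolic H\"older bound for $u$, exactly as in \cite[Section 4]{HSW}. The Schauder estimates of \cite[Theorem 1.1]{BB} then bound all derivatives of $u$, and $u(t)\to u_\infty$ in $C^\infty$.
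\end{proof}

\section{Blow-up analysis}\label{sec5}

By a \emph{scale} we mean a sequence $(x_\nu,\eps_\nu)$ with $x_\nu\to x$ and $\eps_\nu\to0$, together with normal charts at $x_\nu$ converging to one at $x$. We put
\[
B_\nu=\eps_\nu^n\big(\eps_\nu+d(x_\nu,\cdot)\big)^{-2n},\qquad (\mathcal R_\nu u)(y)=\eps_\nu^nu(D_{\eps_\nu}y),
\]
where $u$ is read in the chart and extended by zero. Under this rescaling $L$ converges to $L_\HH$ in $C^\infty_{\rm loc}$. If $w_\nu$ is bounded in $S_1^2(M)$, then a subsequence of $\mathcal R_\nu w_\nu$ converges weakly in $L^{p+1}(\HH^n)$, and strongly in $L^s_{\rm loc}$ for $s<p+1$. We call the limit the \emph{profile} of $w_\nu$ at this scale.

Several scales $(x_{k,\nu},\eps_{k,\nu})$, $1\leq k\leq m$, are called \emph{orthogonal} if
\begin{equation}\label{orth}
\frac{\eps_{i,\nu}}{\eps_{j,\nu}}+\frac{\eps_{j,\nu}}{\eps_{i,\nu}}+\frac{d(x_{i,\nu},x_{j,\nu})^2}{\eps_{i,\nu}\eps_{j,\nu}}\to\infty\qquad(i\neq j).
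\end{equation}
Functions in $C_c^\infty(\HH^n)$, transplanted to $M$ at orthogonal scales, are asymptotically orthogonal in $S_1^2(M)$ to each other and to any fixed function. So if $w^0$ is the weak limit of $w_\nu$ and $w^1,\dots,w^m$ are its profiles, Bessel's inequality gives
\begin{equation}\label{bessel}
\|w^0\|^2+\sum_{k=1}^mb_n\int_{\HH^n}|\nabla w^k|^2\leq\liminf\|w_\nu\|^2 .
\end{equation}

The geometry of $M$ enters only through the next proposition, which is proved in section \ref{sec8}.

\begin{prop}\label{test}
Fix a scale and a compact set $\mathcal B\subset\HH^n\times(0,\infty)$. For large $\nu$ there are smooth functions $V_{\nu,\xi}$ on $M$, depending continuously on $\xi\in\mathcal B$ in $S_1^2(M)$, such that, uniformly in $\xi$:
\begin{itemize}
\item[(i)] $cB_\nu\leq V_{\nu,\xi}\leq CB_\nu$ and $0\leq LV_{\nu,\xi}\leq CB_\nu^p$;
\item[(ii)] $\mathcal R_\nu V_{\nu,\xi}\to U_\xi$ and $\eps_\nu^2\mathcal R_\nu LV_{\nu,\xi}\to U_\xi^p$ locally uniformly;
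\item[(iii)] $E(V_{\nu,\xi})<Y_*$.
\end{itemize}
\end{prop}

Let $u_\nu$ be as in Proposition \ref{loj}, and put $I_*=Y_*^{n+1}/(2n+2)$. The following version of the theorem of Struwe \cite{St} is proved in the appendix. For $n=1$ and for spherical $M$ it is contained in \cite{HSW}.

\begin{theorem}\label{cc}
After passing to a subsequence, there are a solution $u_\infty$ of $Lu_\infty=u_\infty^p$, which is either zero or smooth and positive, $m\geq0$ orthogonal scales, and parameters $\xi_1,\dots,\xi_m$ such that
\[
\Big\|u_\nu-u_\infty-\sum_{k=1}^mV^k_{\nu,\xi_k}\Big\|\to0,\qquad I_\infty=I(u_\infty)+mI_* .
\]
Here $V^k_{\nu,\xi}$ is given by Proposition \ref{test} for the $k$-th scale and a closed ball centred at $\xi_k$.
\end{theorem}

\subsection{The weak limit}
Suppose that $u_\infty>0$. Let $K$ be the finite-dimensional span of the eigenfunctions of $Lv=\lambda u_\infty^{p-1}v$ with $\lambda\leq p$, and let $\Pi$ be the orthogonal projection of $S_1^2(M)$ onto $K$. The analytic implicit function theorem in $C^0(M)$ gives, for small $z\in K$, positive functions $\bar u_z$ with $\bar u_0=u_\infty$ and
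\[
\Pi(\bar u_z-u_\infty)=z,\qquad (1-\Pi)(\bar u_z-L^{-1}\bar u_z^p)=0 .
\]
Both $\bar u_z$ and $L\bar u_z$ depend analytically on $z$ in $C^0(M)$. Differentiating the second equation, we find
\begin{equation}\label{LS}
I''(\bar u_z)(\partial_z\bar u_z,w)=0\qquad\text{for all }w\in K^\perp .
\end{equation}
The \L ojasiewicz inequality (see \cite{Si}) gives $\gamma\in(0,1)$ such that, for small $z$,
\begin{equation}\label{finloj}
I(\bar u_z)-I(u_\infty)\leq C\,|I'(\bar u_z)\partial_z\bar u_z|^{1+\gamma}.
\end{equation}
If $u_\infty=0$, we put $K=0$ and $\bar u_z=0$.

\subsection{Decomposition of $u_\nu$}

\begin{lem}\label{decomp}
For large $\nu$ there are $z_\nu\to0$, $\alpha_{k,\nu}\to1$ and $\xi_{k,\nu}\to\xi_k$ with the following property. Put
\[
v_0=\bar u_{z_\nu},\qquad v_k=\alpha_{k,\nu}V^k_{\nu,\xi_{k,\nu}},\qquad v=\sum_{i=0}^mv_i,\qquad w=u_\nu-v .
\]
Then $\|w\|\to0$, $\Pi w=0$, and $I''(v)(w,w)\geq c\|w\|^2$.
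\end{lem}

\begin{proof}
We require that
\begin{equation}\label{constraints}
\Pi w=0,\qquad\int_{\HH^n}U_{\xi_k}^{p-1}\zeta\,\mathcal R_{k,\nu}w=0\quad\text{for all }\zeta\in K_{\xi_k},\ 1\leq k\leq m .
\end{equation}
The left-hand sides are continuous functions of the parameters $(z,\alpha_k,\xi_k')$. By Theorem \ref{cc} and Proposition \ref{test}(i),(ii), they converge uniformly to $-z$ and to $\int U_{\xi_k}^{p-1}\zeta\,(U_{\xi_k}-\alpha_kU_{\xi_k'})$. This limit map has a nondegenerate zero at $(0,1,\xi_k)$. By degree theory, \eqref{constraints} has solutions converging to that point, and then $\|w\|\to0$.

If the last assertion fails, then $\tilde w=w/\|w\|$ satisfies $p\int v^{p-1}\tilde w^2\geq1-o(1)$ along a subsequence. Let $w^0,\dots,w^m$ be the weak limit and the profiles of $\tilde w$. Since $v^{p-1}\leq\sum v_i^{p-1}$, we obtain
\[
1\leq p\int_Mu_\infty^{p-1}(w^0)^2+\sum_{k=1}^mp\int_{\HH^n}U_{\xi_k}^{p-1}(w^k)^2 .
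\]
By \eqref{constraints}, each $w^i$ is orthogonal to all the relevant eigenfunctions with eigenvalue at most $p$. So the right-hand side is at most $1-c$ times the left-hand side of \eqref{bessel}. This is a contradiction.
\end{proof}

The next estimate is of the type introduced by Bahri and Coron \cite{BC}; compare \cite[Section 5]{B1}. Put $\eta_\nu=\sum_k\eps_{k,\nu}^n$ if $u_\infty>0$, and $\eta_\nu=0$ otherwise.

\begin{lem}\label{interact}
For large $\nu$ we have $I(v)\leq I(v_0)+mI_*-c\,\eta_\nu$.
\end{lem}

\begin{proof}
We omit the index $0$ if $u_\infty=0$. Let $e_{ij}=\int v_jLv_i=e_{ji}>0$. For $a,b\geq0$ we have $(a+b)^{p+1}\geq a^{p+1}+b^{p+1}+(p+1)ab\max(a,b)^{p-1}$. Induction on the number of summands gives
\begin{equation}\label{sum}
I(v)\leq\sum_iI(v_i)+\sum_{i<j}\Big(e_{ij}-\int_Mv_iv_j\max(v_i,v_j)^{p-1}\Big).
\end{equation}

Fix a large $N$. Let $\mathcal D_0=M$, and let $\mathcal D_k=B(x_{k,\nu},N\eps_{k,\nu})$ for $k\geq1$. On $\mathcal D_i$ we have $Lv_i=(1+o(1))v_i^p$. By Proposition \ref{test}(i), the mean of $v_j$ over any ball is at most $C$ times its infimum on that ball. For $i\geq1$, the integral of $v_j$ over $B(x_{i,\nu},2^l\eps_{i,\nu})$ is thus at most $C2^{l(2n+2)}$ times its integral over $B(x_{i,\nu},\eps_{i,\nu})$. On the other hand, $Lv_i\leq C2^{-l(2n+4)}\eps_{i,\nu}^{-n-2}$ on the $l$-th dyadic annulus, while $Lv_i\geq c\eps_{i,\nu}^{-n-2}$ on $B(x_{i,\nu},\eps_{i,\nu})$. Summing over the annuli, we get
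\[
\int_{M\setminus\mathcal D_i}v_jLv_i\leq CN^{-2}e_{ij}.
\]
On $\mathcal D_i\cap\mathcal D_j$, \eqref{orth} shows that $\min(v_i,v_j)=o(1)\max(v_i,v_j)$. Therefore, everywhere on $M$,
\[
v_iv_j\max(v_i,v_j)^{p-1}\geq(1-o(1))\big(1_{\mathcal D_i}v_jLv_i+1_{\mathcal D_j}v_iLv_j\big).
\]
If $N$ is large enough, each bracket in \eqref{sum} is then at most $-e_{ij}/2$. Finally, $e_{0k}\geq c\eps_{k,\nu}^n$ when $u_\infty>0$, and for $k\geq1$ Proposition \ref{test}(iii) gives
\[
I(v_k)\leq\max_{s>0}I(sv_k)=\frac{E(v_k)^{n+1}}{2n+2}\leq I_* .\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{loj}}\label{sec6}

We keep the notation of Lemma \ref{decomp}. For $0\leq s\leq1$, the form $I''(v+sw)$ differs from $I''(v)$ by $o(1)$ in norm. Taylor's formula at $u_\nu$ therefore gives $I(v)\geq I(u_\nu)-I'(u_\nu)w+c\|w\|^2$. With Lemma \ref{interact} and Theorem \ref{cc} we obtain
\begin{equation}\label{almost}
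I(u_\nu)-I_\infty\leq I(v_0)-I(u_\infty)+C\|I'(u_\nu)\|^2-c\big(\|w\|^2+\eta_\nu\big).
\end{equation}
If $u_\infty=0$, this finishes the proof.

Let $u_\infty>0$. Let $\psi$ be a partial derivative of $\bar u_z$ at $z_\nu$, so that $\psi$ and $L\psi$ are uniformly bounded. With $b=u_\nu-v_0=w+\sum_{k\geq1}v_k$, we have
\[
I'(v_0)\psi=I'(u_\nu)\psi-I''(v_0)(\psi,b)+\int_M\big(u_\nu^p-v_0^p-pv_0^{p-1}b\big)\psi .
\]
By \eqref{LS}, $|I''(v_0)(\psi,b)|\leq C\sum_{k\geq1}\int v_k\leq C\eta_\nu$. Since $c\leq v_0\leq C$ and $p\leq2$, the last integrand is bounded by
\[
C\min(b^2,|b|^p)\leq Cw^2+C\sum_{k\geq1}v_k^p ,
\]
and $\int v_k^p\leq C\eps_{k,\nu}^n$. Now \eqref{finloj} yields
\[
I(v_0)-I(u_\infty)\leq C\|I'(u_\nu)\|^{1+\gamma}+C\big(\|w\|^2+\eta_\nu\big)^{1+\gamma}.
\]
For large $\nu$ the last term is absorbed by the negative term in \eqref{almost}. This proves Proposition \ref{loj}. \qed

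\section{The CR positive mass theorem}\label{sec7}

\subsection{An inequality for exact forms}
A $(k,0)$-form on $M$ is a section of $\Lambda^k(T^{1,0}M)^*$, and $\partial_b$ is the conjugate of Kohn's operator $\bar\partial_b$. Once $\theta$ is chosen, we regard these sections as differential forms annihilated by $T$ and $T^{0,1}M$. For an $(n,0)$-form $\phi$ we write $\nabla'\phi=(\phi_\alpha)$ and $\nabla''\phi=(\phi_{\bar\alpha})$. Then $|\partial_b^*\phi|=|\nabla''\phi|$. Also, $\nabla''\phi=0$ if and only if $\theta\wedge\phi$ is closed.

The commutation relations \cite[Lemma 2.3]{Lee} give $\phi_{\alpha\bar\alpha}-\phi_{\bar\alpha\alpha}=in\phi_0+R_\theta\phi$. We define
\begin{align*}
P\phi&=n(\phi_{\bar\alpha\alpha}-i\phi_0)=-\phi_{\alpha\bar\alpha}+(n+1)\phi_{\bar\alpha\alpha}+R_\theta\phi,\\
q_\theta(\phi)&=|\nabla'\phi|^2-(n+1)|\nabla''\phi|^2+R_\theta|\phi|^2,\\
Q(\phi)&=\int_M\langle P\phi,\phi\rangle\,dV_\theta .
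\end{align*}
For smooth $\phi$, integration by parts gives $Q(\phi)=\int_Mq_\theta(\phi)\,dV_\theta$.

The form $Q$ comes from the middle operator of Rumin's complex \cite{R}. Wedge product with $d\theta$ maps $(n-1,0)$-forms isometrically onto horizontal $(n,1)$-forms. So there is a unique $(n-1,0)$-form $\psi$ for which $\phi^\sharp=\phi+\theta\wedge\psi$ satisfies $\theta\wedge d\phi^\sharp=0$, and $|\psi|=|\nabla''\phi|$. The form $\phi^\sharp$ does not depend on $\theta$. Consider the Hermitian form
\[
\hel(\eta,\eta')=-i^{n^2+1}n!\int_Md\eta\wedge\overline{\eta'}
\]
on $n$-forms, and write $\hel(\eta)=\hel(\eta,\eta)$.

\begin{lem}\label{helicity}
For every smooth $(n,0)$-form $\phi$ and $(n-1,0)$-form $\gamma$,
\[
\hel(\phi^\sharp+\theta\wedge\gamma)=\frac1nQ(\phi)+\|\gamma\|_{L^2}^2 .
\]
Moreover, $P\phi=0$ on any open set where $\phi$ is the restriction of a closed holomorphic $n$-form.
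\end{lem}

\begin{proof}
Since $\theta\wedge d\phi^\sharp=0$, we have $\hel(\phi^\sharp,\theta\wedge\gamma)=0$. Next,
\[
\hel(\theta\wedge\gamma)=i^{(n-1)^2}n!\int_M\theta\wedge d\theta\wedge\gamma\wedge\bar\gamma=\|\gamma\|_{L^2}^2 .
\]
So $\hel(\phi^\sharp+\theta\wedge\gamma)=\hel(\phi^\sharp)+\|\gamma\|^2_{L^2}$. By \eqref{structure}, $d\phi\wedge\bar\phi=\theta\wedge\phi_0\wedge\bar\phi$, and hence $\hel(\phi)=\int\langle-i\phi_0,\phi\rangle dV_\theta$. Taking $\gamma=-\psi$, we get
\[
\hel(\phi^\sharp)=\int_M\big(\langle-i\phi_0,\phi\rangle-|\nabla''\phi|^2\big)dV_\theta=\frac1nQ(\phi).
\]
The pull-back to $M$ of a closed holomorphic $n$-form is its own lift $\phi^\sharp$, so $d\phi^\sharp=0$. The last claim follows by polarizing the identity just proved.
\end{proof}

\begin{prop}\label{key}
If $\phi=\partial_b\beta$ for a smooth $(n-1,0)$-form $\beta$ on $M$, then $Q(\phi)\leq0$. Moreover, for each smooth $n$-form $\eta$ on $M$ there is $C_\eta$, independent of $\phi$, with
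\begin{equation}\label{quant}
|\hel(\phi^\sharp,\eta)|^2\leq-C_\eta\,Q(\phi).
\end{equation}
\end{prop}

\begin{proof}
Extend $\beta$ to a smooth $(n-1,0)$-form on $\overline\Omega$. The map $\alpha\mapsto\alpha\wedge\omega$ is a constant multiple of the Hodge star on $(n,0)$-forms, and identifies them with $(n+1,1)$-forms. For smooth $\alpha$, it follows that $\alpha\wedge\omega$ lies in the domain of $\bar\partial^*$ exactly when $\alpha$ restricts to zero on $T^{1,0}M$. In that case $\bar\partial^*(\alpha\wedge\omega)=0$ exactly when $\partial\alpha=0$.

Let $N$ be the $\bar\partial$-Neumann operator on $(n+1,2)$-forms. By Kohn's theorem \cite{FK} it preserves smoothness up to the boundary. Define a smooth $\alpha$ by
\[
\alpha\wedge\omega=\bar\partial^*N\bar\partial(\partial\beta\wedge\omega).
\]
This form lies in the kernel of $\bar\partial^*$, and $\bar\partial(\alpha\wedge\omega)=\bar\partial(\partial\beta\wedge\omega)$. Since $d\omega=0$, the $(n,0)$-form $\Phi=\partial\beta-\alpha$ satisfies
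\[
\partial\Phi=0,\qquad\bar\partial\Phi\wedge\omega=0,\qquad\Phi|_{T^{1,0}M}=\phi .
\]
Thus $d\Phi$ is a primitive $(n,1)$-form. By Stokes' theorem and the pointwise Hodge--Riemann relations,
\[
\hel(\Phi|_M)=i^{(n+1)^2}n!\int_\Omega d\Phi\wedge\overline{d\Phi}=-n!\,\|d\Phi\|_{L^2(\Omega)}^2 .
\]
The pull-back $\Phi|_M$ equals $\phi^\sharp+\theta\wedge\gamma$ for some $(n-1,0)$-form $\gamma$. Lemma \ref{helicity} gives
\[
-\frac1nQ(\phi)=n!\,\|d\Phi\|_{L^2(\Omega)}^2+\|\gamma\|_{L^2(M)}^2 .
\]
Finally, extend $\eta$ to $\overline\Omega$. By Stokes' theorem, $|\hel(\Phi|_M,\eta)|\leq C_\eta\|d\Phi\|_{L^2(\Omega)}$ and $|\hel(\theta\wedge\gamma,\eta)|\leq C_\eta\|\gamma\|_{L^2(M)}$. This proves \eqref{quant}.
\end{proof}

Under a change $\hat\theta=u^{2/n}\theta=e^\sigma\theta$ we have $|\phi|_{\hat\theta}=|\phi|_\theta/u$ and
\[
\hat\nabla_{\bar\alpha}\phi=\phi_{\bar\alpha}+\sigma_{\bar\alpha}\phi,\qquad \hat\nabla_\alpha\phi=\phi_\alpha-(n+1)\sigma_\alpha\phi .
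\]
The first formula comes from computing $d(\hat\theta\wedge\phi)$, and the second from compatibility with the metric. By \eqref{conf}, $e^\sigma R_{\hat\theta}=R_\theta-(n+1)\Delta_b\sigma-n(n+1)\sigma_\alpha\sigma_{\bar\alpha}$. Expanding the squares, we find
\[
q_{\hat\theta}(\phi)\,dV_{\hat\theta}=\Big(q_\theta(\phi)-b_n\operatorname{div}\big(|\phi|^2\nabla\log u\big)\Big)dV_\theta .
\]
So if $\phi$ and $u$ are smooth near the support of a real cut-off function $\kappa$, then
\begin{equation}\label{flux}
\begin{split}
\int\kappa\,q_{\hat\theta}(\phi)\,dV_{\hat\theta}={}&\RE\int\kappa\langle P\phi,\phi\rangle\,dV_\theta+F(\kappa,\phi)\\
&+b_n\int|\phi|^2\langle\nabla\kappa,\nabla\log u\rangle\,dV_\theta .
\end{split}
\end{equation}
Here $F(\kappa,\phi)$ is an integral over the support of $d\kappa$ which does not involve $u$.

\subsection{A formula for the mass}
Fix a flat normal chart at $x$, and let $\theta$, $G$ and $G^\delta$ be as in \eqref{mdelta}. Put $\varpi=\min(\rho,\delta)^{n+1}$, so that $h^\delta=O_\rho(\rho^2\varpi)$.

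\begin{lem}\label{green}
We have $G^\delta-\Gamma=O_\rho(\varpi\rho^{-2n})$, with constants independent of small $\delta$. Consequently $G-\Gamma=O_\rho(\rho^{1-n})$ near $x$.
\end{lem}

\begin{proof}
By \eqref{scaling}, $L_{h^\delta}(G^\delta-\Gamma)$ is $O_\rho(\rho^{-n-1})$ and vanishes for $\rho\geq2\delta$. Since $n\geq2$, the convolution $\mathcal S$ of $\rho^{-n-1}$ with $\Gamma$ converges. It is positive, homogeneous of degree $1-n$, and smooth away from $0$. By \eqref{scaling} again, $L_{h^\delta}\mathcal S\geq\frac12\rho^{-n-1}$. The operator $L_{h^\delta}$ is positive, and $\mathcal S$ decays more slowly than $G^\delta-\Gamma$. So the maximum principle gives $|G^\delta-\Gamma|\leq C\rho^{1-n}$.

On $\{\rho>2\delta\}$ the difference is annihilated by $L_\HH$, so comparison with $\Gamma$ bounds it by $C\delta^{n+1}\rho^{-2n}$. Interior estimates give the bounds for the derivatives.
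\end{proof}

Let $\hat\theta=G^{2/n}\theta$ on $\hat M=M\setminus\{x\}$, and let $\hat\theta_\delta=(G^\delta)^{2/n}\Theta_{h^\delta}$ on $M_\delta\setminus\{0\}$. Both forms have zero scalar curvature. For a constant $a>0$ put
\[
\beta^\circ=a\,\frac{z_1}w\,d\Big(\frac{z_2}w\Big)\wedge\dots\wedge d\Big(\frac{z_n}w\Big).
\]
When $h=0$, the form $\Gamma^{2/n}\Theta$ is a constant multiple of the pull-back of $\Theta$ under the inversion $(z,w)\mapsto(z/w,-1/w)$. So in this case $\partial_b\beta^\circ$ is parallel for $\Gamma^{2/n}\Theta$, and we choose $a$ so that it has length one.

On $M_\delta\setminus\{0\}$ the form $\phi^\delta=\partial_b\beta^\circ$ is smooth, also at $\infty$, and $P\phi^\delta=0$ by Lemma \ref{helicity}. Let $\hat\nabla=(\nabla',\nabla'')$ denote the horizontal derivative of $\hat\theta_\delta$ or of $\hat\theta$. Comparing with the case $h=0$ by scaling and Lemma \ref{green}, we obtain $|\phi^\delta|_{\hat\theta_\delta}=1+O(\varpi)$ and
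\begin{equation}\label{small}
\int_{M_\delta\setminus\{0\}}|\hat\nabla\phi^\delta|^2dV_{\hat\theta_\delta}\leq C\int_{\HH^n}\varpi^2\rho^{-4n-2}dV_\Theta\leq C\delta^2 .
\end{equation}

On $\overline\Omega$ the function $w$ has no zero near $x$ other than $x$. Let $\chi_0$ be a cut-off function on $\overline\Omega$ with small support, equal to $1$ near $x$. Put
\[
\phi^\circ=\partial_b(\chi_0\beta^\circ),\qquad \mathcal A=\{\phi^\circ+\partial_b\beta:\ \beta\text{ smooth with compact support in }\hat M\}.
\]
For $\phi\in\mathcal A$, the form $P\phi$ vanishes near $x$, so $Q(\phi)=\int_{\hat M}\langle P\phi,\phi\rangle dV_\theta$ is defined. As in \eqref{small}, $\hat\nabla\phi\in L^2(\hat\theta)$. In the rest of this section, $\|\cdot\|_2$, $\nabla'$, $\nabla''$ and $\partial_b^*$ refer to $\hat\theta$.

\begin{lem}\label{formula}
The limit $\mass$ exists, and for every $\phi\in\mathcal A$
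\begin{equation}\label{massformula}
\mass=\|\nabla'\phi\|_2^2-(n+1)\|\nabla''\phi\|_2^2-Q(\phi).
\end{equation}
Moreover, $Q(\phi)\leq0$, and \eqref{quant} holds for $\eta$ with compact support in $\hat M$.
\end{lem}

\begin{proof}
Let $\kappa_s=1-\chi(\rho/s)$ with $s$ small. Apply \eqref{flux} on $M$ to $\phi$ and $G$, and on $M_\delta$ to $\phi^\delta$ and $G^\delta$. On $M_\delta$ we use a smooth contact form which equals $\Theta_h$ near $0$. The two terms $F$ coincide. With $g=G-G^\delta$, subtraction gives
\begin{align*}
&\int\kappa_sq_{\hat\theta}(\phi)\,dV_{\hat\theta}-\int\kappa_sq_{\hat\theta_\delta}(\phi^\delta)\,dV_{\hat\theta_\delta}-\RE Q(\phi)\\
&\qquad=b_n\int\frac{|\phi|_\theta^2}{GG^\delta}\big\langle\nabla\kappa_s,\,G^\delta\nabla g-g\nabla G^\delta\big\rangle\,dV_\theta .
\end{align*}
As $s\to0$, the fraction tends to $1$ uniformly on the support of $d\kappa_s$. The function $g$ is smooth and $-b_n\int\langle\nabla\kappa_s,\nabla\Gamma\rangle dV_\Theta=1$. So the right-hand side tends to $g(x)=\mass_\delta$. By \eqref{small}, $\mass_\delta$ differs by $O(\delta^2)$ from the real part of the right-hand side of \eqref{massformula}.

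Now replace $w$ by $w+i\tau$, $\tau>0$, in $\beta^\circ$. This function has no zeros on $\overline\Omega$ near $x$. So $\phi$ is replaced by a smooth $\partial_b$-exact form $\phi^\tau$ on $M$, to which Proposition \ref{key} applies. By Lemma \ref{helicity}, $P\phi^\tau$ vanishes on a neighbourhood of $x$ which does not depend on $\tau$. Away from $x$, $\phi^\tau\to\phi$ smoothly as $\tau\to0$. Hence $Q(\phi^\tau)\to Q(\phi)$. This shows that $Q(\phi)$ is real and nonpositive, and proves the remaining claims.
\end{proof}

\begin{lem}\label{inf}
We have $\inf_{\phi\in\mathcal A}\|\nabla''\phi\|_2=0$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the $L^2(\hat\theta)$-closure of the set of forms $\partial_b^*\psi$, where $\psi$ is a smooth $(n,0)$-form with compact support in $\hat M$. We first show that $\partial_b^*\phi^\circ\in\mathcal C$.

Let $\zeta^\circ=a'\,d(1/w)\wedge d\beta^\circ$. We choose the constant $a'$ so that $\zeta^\circ$ restricts to $\Gamma^{2/n}\Theta\wedge\partial_b\beta^\circ$ when $h=0$. The $(n+1,1)$-form $\bar\partial\chi_0\wedge\zeta^\circ$ is smooth and $\bar\partial$-closed on $\overline\Omega$. The Grauert--Riemenschneider theorem \cite{GR} states that $H^1(\Omega,K_\Omega)=0$. By Kohn's theory \cite{FK}, the form therefore equals $\bar\partial\zeta'$ with $\zeta'$ smooth on $\overline\Omega$.

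Then $\chi_0\zeta^\circ-\zeta'$ is closed on $\overline\Omega\setminus\{x\}$. Write its pull-back to $\hat M$ as $\hat\theta\wedge\phi^*$, so that $\partial_b^*\phi^*=0$. By Lemma \ref{green} and scaling, $|\phi^\circ-\phi^*|_\theta\leq C\rho^{1-n}$. Hence
\[
\int_{\hat M}|\nabla\kappa_s|_{\hat\theta}^2\,|\phi^\circ-\phi^*|_{\hat\theta}^2\,dV_{\hat\theta}=\int_M|\nabla\kappa_s|_\theta^2\,|\phi^\circ-\phi^*|_\theta^2\,dV_\theta\leq Cs^2 .
\]
So $\partial_b^*(\kappa_s(\phi^\circ-\phi^*))\to\partial_b^*\phi^\circ$ in $L^2(\hat\theta)$, as claimed. It follows that $\partial_b^*\mathcal A\subset\mathcal C$.

Let $\varsigma\in\mathcal C$ be the element of least norm in the closure of the affine space $\partial_b^*\mathcal A$. In the sense of distributions, $\partial_b^*\varsigma=0$ because $\varsigma\in\mathcal C$, and $\partial_b^*\partial_b\varsigma=0$ by minimality. The Kohn Laplacian is hypoelliptic in degrees $1,\dots,n-1$ \cite{FK,FS}, and $\varsigma$ has degree $n-1\geq1$. So $\varsigma$ is smooth. Testing with $\kappa_s^2\varsigma$ gives
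\[
\|\kappa_s\partial_b\varsigma\|_2\leq C\sup|\nabla\kappa_s|_{\hat\theta}\,\|\varsigma\|_2\leq Cs\,\|\varsigma\|_2 .
\]
Thus $\partial_b\varsigma=0$, which means that $\varsigma\perp\mathcal C$. Hence $\varsigma=0$.
\end{proof}

\subsection{Proof of Theorem \ref{pmt}}
Choose $\phi_j\in\mathcal A$ with $\|\nabla''\phi_j\|_2\to0$. Lemma \ref{formula} gives $\mass\geq0$.

Suppose that $\mass=0$. Then $\|\nabla'\phi_j\|_2\to0$ and $Q(\phi_j)\to0$. Since $R_{\hat\theta}=0$ and $Y(M)>0$, Kato's inequality gives
\[
\|\phi_j-\phi^\circ\|_{L^{p+1}(\hat\theta)}\leq C\|\hat\nabla(\phi_j-\phi^\circ)\|_2\leq C .
\]
So a subsequence converges weakly on compact sets to a form $\phi$ with $\hat\nabla\phi=0$ and $\phi-\phi^\circ\in L^{p+1}(\hat\theta)$. Now $|\phi^\circ|_{\hat\theta}\to1$ at $x$, and $\hat\theta$ has infinite volume near $x$, so $\phi\neq0$. Being horizontally parallel, $\phi$ is smooth and vanishes nowhere.

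By \eqref{quant}, $d\phi^\sharp=0$. Since $\nabla''\phi=0$, the Reeb field $\hat T$ of $\hat\theta$ satisfies $\iota_{\hat T}\phi^\sharp=0$. Thus $\mathcal L_{\hat T}\phi^\sharp=0$. The kernel of $\phi$ in the complexified contact bundle is $T^{0,1}M$. Therefore $\hat T$ is an infinitesimal CR automorphism of $\hat M$.

On every open subset of $M$, the infinitesimal CR automorphisms are the projections of the parallel sections of the adjoint tractor bundle, for a certain smooth linear connection defined on all of $M$ \cite[Section 3]{Cap}. A parallel section extends smoothly across a point, as one sees by parallel transport along the lines of one coordinate direction. So $\hat T$ extends to a smooth CR vector field on $M$.

Its contact Hamiltonian is $\theta(\hat T)=G^{-2/n}$, which is $O_\rho(\rho^4)$ by Lemma \ref{green}. Hence $|\hat T|\leq C\rho^3$ in a Riemannian metric on $M$, and the $1$-jet of $\hat T$ at $x$ vanishes. If $M$ is not the sphere, its CR automorphism group is compact by Schoen's theorem \cite{Sch}. Then $\hat T$ is a Killing field of some Riemannian metric, and so it vanishes identically. This is absurd, and the theorem follows. \qed

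\section{The test functions}\label{sec8}

\subsection{The second variation at the sphere}
Put
\[
N_{jk}=j(j-1)(k+n)(k+n+1),\qquad\lambda_{jk}=2jk+n(j+k-1).
\]
For $g\in\mathcal H_{j,k}$, \eqref{spec} and the commutation relations give
\[
g_{\alpha\beta\bar\beta}=\big(-j(k+n)-(j-k)+n+1\big)g_\alpha=-(j-1)(k+n+1)g_\alpha .
\]
Hence $g_{\alpha\beta\bar\beta\bar\alpha}=N_{jk}g$ and $\|g_{\alpha\beta}\|_{L^2}^2=N_{jk}\|g\|_{L^2}^2$. Expanding the products, one also checks that
\begin{equation}\label{NN}
N_{jk}-N_{kj}=(n+1)(j-k)\lambda_{jk}.
\end{equation}

Let $\mathcal U$ be any bubble, and use it to identify $\HH^n\cup\{\infty\}$ with the sphere. Let $h\in C_c^\infty(\HH^n)$ be real, put $\dot L=\partial_sL_{sh}|_{s=0}$, and expand $g=\mathcal U^{2/n}h=\sum g_{jk}$ in spherical harmonics.

\begin{lem}\label{second}
There is a unique $\psi\in C^\infty(S^{2n+1})$ which is orthogonal to $\mathcal H_{1,0}\oplus\mathcal H_{0,1}$ and satisfies
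\begin{equation}\label{psi}
(L_\HH-p\,\mathcal U^{p-1})(\mathcal U\psi)=-\dot L\,\mathcal U .
\end{equation}
The function $e(s)=E_{sh}(\mathcal U(1+s\psi))$ satisfies $e(0)=Y_*$, $e'(0)=0$ and
\[
e''(0)=-c_n\sum_{j,k\geq2}\frac{N_{jk}N_{kj}}{\lambda_{jk}}\|g_{jk}\|_{L^2}^2 ,
\]
where $c_n>0$ depends only on $n$.
\end{lem}

\begin{proof}
At first let $\psi$ be arbitrary. The number $e(s)$ is the normalized total scalar curvature of a smooth family of pseudohermitian structures on the sphere. We rescale so that the initial contact form is $\theta=\theta_S$, which multiplies $g$ by a constant. By Gray's theorem we may reparametrize so that the contact bundle is fixed. The contact forms are then $e^{s\sigma+O(s^2)}\theta$, where $\sigma-\frac2n\psi$ does not depend on $\psi$. The CR structures are spanned by $Z_{\bar\beta}+s\mu_{\bar\alpha\bar\beta}Z_\alpha+O(s^2)$, where $Z_\alpha$ now denotes a unitary frame of $\theta$.

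To find $\mu$, let $F_s$ be the local CR embeddings into $\CC^{n+1}$, and write $\dot F=fF_0+f^\alpha F_\alpha$ with $F_0=TF$. For the graph parametrization $\dot F=ih\,\partial_tF$, so $\IM f=g$. Reparametrization does not change $\IM f$, and by composing with a contact flow we may assume that $f=ig$. Differentiating the CR equation gives $Z_{\bar\beta}\dot F+\mu_{\bar\alpha\bar\beta}F_\alpha=0$. Since $F_{\alpha\bar\beta}=i\delta_{\alpha\beta}F_0$ and $F_{0\bar\beta}=0$, this says that $f^\beta=if_{\bar\beta}$ and $\mu_{\bar\alpha\bar\beta}=g_{\bar\alpha\bar\beta}$.

Next we vary the CR structure at an arbitrary pseudohermitian structure, keeping $\theta$ fixed, so that $\dot\theta^\alpha=-\mu_{\bar\alpha\bar\beta}\theta^{\bar\beta}$. By \eqref{structure},
\[
\omega_\alpha{}^\alpha(T)=-(\mathcal L_T\theta^\alpha)(Z_\alpha),\qquad A_{\bar\alpha\bar\beta}=(\mathcal L_T\theta^\alpha)(Z_{\bar\beta}).
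\]
Hence $\dot\omega_\alpha{}^\alpha(T)=2i\IM(A_{\alpha\beta}\mu_{\bar\alpha\bar\beta})$, and $\dot A_{\bar\alpha\bar\beta}=-\mu_{\bar\alpha\bar\beta,0}$ if $A=0$. Since $R\,dV=ni\,d\omega_\alpha{}^\alpha\wedge\theta\wedge d\theta^{n-1}$, Stokes' theorem gives
\begin{equation}\label{first}
\frac d{ds}\int R\,dV=n\int i\dot\omega_\alpha{}^\alpha(T)\,dV=-2n\IM\int A_{\alpha\beta}\mu_{\bar\alpha\bar\beta}\,dV .
\end{equation}
The sphere has zero torsion and constant curvature, so $e'(0)=0$.

The Hessian has three parts. Differentiating \eqref{first} in the direction $\mu$ gives $2n\IM\int g_{\alpha\beta,0}\,g_{\bar\alpha\bar\beta}$. Differentiating it in the direction $\sigma$, by \eqref{conf}, gives the mixed term $-2n\RE\int\sigma_{\alpha\beta}g_{\bar\alpha\bar\beta}$, which occurs twice. By \eqref{spec}, the conformal part is $n(n+1)\sum_{j+k\geq1}\lambda_{jk}\|\sigma_{jk}\|^2$. Since $g$ and $\sigma$ are real, $e''(0)$ is a positive multiple of
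\[
\sum_{j+k\geq2}\Big[(j-k)(N_{jk}-N_{kj})\|g_{jk}\|^2-2(N_{jk}+N_{kj})\RE\langle\sigma_{jk},g_{jk}\rangle+(n+1)\lambda_{jk}\|\sigma_{jk}\|^2\Big].
\]
This expression has a smooth minimizer $\sigma$. By \eqref{NN} its minimum is
\[
\sum_{j+k\geq2}\frac{(N_{jk}-N_{kj})^2-(N_{jk}+N_{kj})^2}{(n+1)\lambda_{jk}}\|g_{jk}\|^2=-\frac4{n+1}\sum_{j,k\geq2}\frac{N_{jk}N_{kj}}{\lambda_{jk}}\|g_{jk}\|^2 .
\]
The Euler--Lagrange equation says that the derivative $\dot R$ of the scalar curvature is constant. Adding a constant to $\psi$, we arrange that $\dot R=0$, which is \eqref{psi}. The kernel of the operator in \eqref{psi} is $\mathcal U(\mathcal H_{1,0}\oplus\mathcal H_{0,1})$, and this gives the normalization and the uniqueness.
\end{proof}

For $v\in\CC^n$ put $Z_v=v_\alpha Z_\alpha$, again with the Heisenberg fields. If $v,v'$ are orthonormal, then $Z_v$ and $\bar Z_{v'}=\overline{Z_{v'}}$ commute.

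\begin{lem}\label{inject}
Let $H$ be a polynomial in Chern--Moser normal form. If $\bar Z_{v'}^2Z_v^2H=0$ for all orthonormal pairs $v,v'$, then $H=0$.
\end{lem}

\begin{proof}
Suppose $H\neq0$, and let $H^{j,k}$ be a nonzero component with $j+k$ minimal. The terms of lowest degree in $(z,\bar z)$ show that $\bar\partial_{v'}^2\partial_v^2H^{j,k}=0$ for each $t$. The solutions of these equations in bidegree $(j,k)$ form a $U(n)$-invariant space. That space is therefore a sum of some of the inequivalent irreducible modules $|z|^{2l}\mathcal H_{a,b}(\CC^n)$ with $a+l=j\geq2$ and $b+l=k\geq2$.

Such a module contains $|z|^{2l}z_1^a\bar z_2^b$. This polynomial has nonnegative coefficients, so it is annihilated by $\partial_{z_1}^2\partial_{\bar z_2}^2$ only if $l<(2-a)_++(2-b)_+$. This leaves
\[
|z|^2\mathcal H_{1,1},\qquad|z|^4\mathcal H_{0,0},\qquad|z|^4\mathcal H_{1,0},\qquad|z|^4\mathcal H_{0,1},\qquad|z|^6\mathcal H_{0,0}.
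\]
These are exactly the components excluded by \eqref{CM}. So $H^{j,k}=0$, a contradiction.
\end{proof}

\subsection{The energy on $M_\delta$}
Fix a scale and a compact set $\mathcal B$ as in Proposition \ref{test}. We drop the index $\nu$ from $\eps$ and $h$, and take $\nu$ so large that $\eps\ll\delta$. For $\xi\in\mathcal B$ put
\[
\mathcal U=\eps^{-n}U_\xi\circ D_{1/\eps},\qquad\ell=\eps+\rho,\qquad\hat\ell=\min(\ell,\delta),\qquad\varpi=\sum_{l=2}^n|h_l|\hat\ell^{\,l}+\hat\ell^{\,n+1},
\]
where $|\cdot|$ is a fixed norm on polynomials of weight at most $n+2$. Then $\mathcal U$ is comparable to $\eps^n\ell^{-2n}$, and
\[
\mathcal U=O_\ell(\mathcal U),\qquad h^\delta=O_\ell(\ell^2\varpi),\qquad\varpi\leq C\hat\ell^2 .
\]
Let $\psi$ and $e(s)$ be given by Lemma \ref{second} for $h^\delta$, and put $W=\mathcal U(1+\psi)$.

\begin{lem}\label{model}
For small $\delta$ and large $\nu$ we have $|\psi|\leq C\hat\ell^2$ and
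\[
E_{h^\delta}(W)\leq Y_*+(C\delta^2-\Lambda_\nu)\eps^{2n},
\]
where $C$ is independent of $\nu$, $\xi$ and $\delta$, and $\Lambda_\nu\geq0$. If the limit chart is not flat, then $\Lambda_\nu\to\infty$ uniformly in $\xi$.
\end{lem}

\begin{proof}
\emph{Step 1: the remainder.} On the sphere, the generalized inverse of the operator in \eqref{psi} has a kernel bounded by a multiple of the Green function. This follows by iterating the resolvent identity. So $|\mathcal U\psi|$ is at most $C$ times the convolution of $|\dot L\mathcal U|$ with $\Gamma$. By \eqref{scaling}, $\dot L\mathcal U=O_\ell(\varpi\ell^{-2}\mathcal U)$, and this function is supported in $\{\rho\leq2\delta\}$.

For $0<l<2n$, the convolution of $\ell^{\,l-2n-2}1_{\{\rho\leq2\delta\}}$ with $\Gamma$ is at most $C\hat\ell^{\,l}\ell^{-2n}$. Since $n+1<2n$, we get $|\psi|\leq C\varpi$. Interior estimates for \eqref{psi}, on balls of radius $c\ell$, improve this to $\mathcal U\psi=O_\ell(\varpi\,\mathcal U)$.

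The measure $\ell^{-2}\mathcal U^2dV_\Theta$ has bounded mass and dominates a multiple of $\mathcal U^{p+1}dV_\Theta$. By \eqref{scaling}, the $j$-th derivatives in $s$ of the numerator of $e(s)$ and of the volume are at most $C\int\varpi^j\ell^{-2}\mathcal U^2$. H\"older's inequality gives $|e'''(s)|\leq C\int\varpi^3\ell^{-2}\mathcal U^2$ for $0\leq s\leq1$. Now
\[
\varpi^3\leq C\hat\ell^2\varpi^2\leq C\sum_{l<n}|h_l|^2\hat\ell^{\,2l+1}+C\hat\ell^{\,2n+2},
\]
and the radial part of the measure is at most $C\eps^{2n}\ell^{-2n-1}d\ell$ on $\{\ell\geq\eps\}$. With $a=\sum_{l=2}^n|h_l|\eps^l$, we conclude that
\begin{equation}\label{taylor}
E_{h^\delta}(W)=e(1)\leq Y_*+\tfrac12e''(0)+C\eps a^2+C\delta^2\eps^{2n}.
\end{equation}

\emph{Step 2: the Hessian.} Let $g'=\sum_{j,k\geq2}g_{jk}$ and $h'=\mathcal U^{-2/n}g'$. For $j,k\geq2$ we have $N_{jk}N_{kj}/\lambda_{jk}\geq c(jk)^3$. By \eqref{spec} and the Folland--Stein embedding,
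\[
-e''(0)\geq c\,\|(1-\Delta_b)^{3/2}g'\|_{L^2}^2\geq c\,\|g'_{\alpha\beta}\|_{L^{p+1}}^2 .
\]
The operator $f\mapsto f_{\alpha\beta}+iA_{\alpha\beta}f$ is covariant when $f$ scales like the contact form, as follows from \eqref{conf}. Both $\Theta$ and $\theta_S$ have zero torsion. Therefore the spherical norm of $(\mathcal U^{2/n}f)_{\alpha\beta}$ is a constant multiple of $|ZZf|=(\sum_{\alpha,\beta}|Z_\alpha Z_\beta f|^2)^{1/2}$. Thus
\begin{equation}\label{J}
-e''(0)\geq cJ^2,\qquad J^{p+1}=\int_{\HH^n}|ZZh'|^{p+1}\,\mathcal U^{p+1}dV_\Theta .
\end{equation}
Since $N_{jk}=0$ for $j\leq1$, covariance also shows that $h^\delta-h'$ is a sum of two smooth functions, one annihilated by all $Z_\alpha Z_\beta$ and the other by all $\bar Z_\alpha\bar Z_\beta$. Hence, for orthonormal $v,v'$,
\begin{equation}\label{same}
\bar Z_{v'}^2Z_v^2h^\delta=\bar Z_{v'}^2Z_v^2h' .
\end{equation}

\emph{Step 3: a lower bound for $J$.} Let $\mathcal O_s=\{s/2<\rho<s\}$. By Lemma \ref{inject}, finitely many functionals of the form
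\[
H\mapsto\int(Z_v^2H)\,\bar Z_{v'}^2\varphi\,dV_\Theta,\qquad\varphi\in C_c^\infty(\mathcal O_1),
\]
separate the polynomials in normal form of weight at most $n+2$. For $\eps\leq s\leq\delta$, apply them to $s^{-2}h\circ D_s=\sum_ls^lh_l+O(s^{n+1})$. By \eqref{same} we may replace $h$ by $h'$. Let $J_s$ be defined like $J$, with the integral taken over $\mathcal O_s$. Since $\mathcal U$ is comparable to $\eps^ns^{-2n}$ there, H\"older's inequality gives
\begin{equation}\label{annulus}
\sum_{l=2}^n|h_l|s^l\leq C(s/\eps)^nJ_s+Cs^{n+1}.
\end{equation}
Taking $s=\eps$, we get $a\leq CJ+C\eps^{n+1}$. So for small $\eps$, \eqref{taylor} and \eqref{J} give the required inequality with $\Lambda_\nu=cJ^2\eps^{-2n}$.

If the limit chart is not flat, then $|h_l|\geq c$ for some $l\leq n$ and all large $\nu$. By \eqref{annulus} there is $s_0>0$ such that $J_s\geq c\eps^n$ whenever $\eps\leq s\leq s_0$. Summing $J_s^{p+1}$ over the disjoint annuli with $s=2^i\eps$, we see that $J\eps^{-n}\to\infty$.
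\end{proof}

\subsection{Proof of Proposition \ref{test}}
Choose smoothly convergent contact forms $\theta_\nu=\varphi_\nu^{2/n}\theta_0$ which equal $\Theta_h$ in the charts, so that $\varphi_\nu(x_\nu)=1$. Let $\delta$ be small and fixed; it is chosen below. Define
\[
f=\chi(4\rho/\delta)\,W^p,\qquad v=L_{\theta_\nu}^{-1}f,\qquad V_{\nu,\xi}=\varphi_\nu v .
\]
These functions depend continuously on $\xi$, and $LV_{\nu,\xi}=\varphi_\nu^pf$. To prove uniformity in $\xi$, it suffices to consider a convergent sequence $\xi_\nu\to\xi$.

Since $|\psi|\leq C\hat\ell^2$, the assertions about $LV_{\nu,\xi}$ in (i) and (ii) are clear. The two-sided bound for the Green function gives the rest of (i). By interior estimates, $\mathcal R_\nu V_{\nu,\xi_\nu}$ subconverges locally uniformly. Each limit solves $L_\HH V=U_\xi^p$ and tends to zero at infinity, so it equals $U_\xi$. This proves (ii).

For (iii), let $v^\delta$ be the solution of $L_{h^\delta}v^\delta=f$ on $M_\delta$. The measures $\eps^{-n}f\,dV_h$ converge to $c_\xi$ times the Dirac mass at the centre, where $c_\xi=\int U_\xi^p$. The contact forms on $M$ and the structures on $M_\delta$ converge smoothly, and their operators are positive. Hence $\eps^{-n}v$ and $\eps^{-n}v^\delta$ are locally bounded in $L^1$. They converge as distributions to $c_\xi G$ and $c_\xi G^\delta$, where the Green functions are those of the limit chart.

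The difference $v-v^\delta$ is annihilated by $L_h$ on $\{\rho<\delta\}$. By interior estimates, $\eps^{-n}(v-v^\delta)$ therefore converges uniformly on $\{\rho\leq\delta/2\}$, which contains the support of $f$. Thus
\begin{equation}\label{compare}
\int fv\,dV_h=\int fv^\delta\,dV_h+\big(c_\xi^2\,\mass_\delta+o(1)\big)\eps^{2n}.
\end{equation}

Let $\mathcal V=\int W^{p+1}dV_{h^\delta}$, and let $|f|_*$ be the norm of $f$ in $L^{(p+1)/p}(dV_h)$. Then
\[
\int fW\,dV_h=\mathcal V+O(\eps^{2n+2}),\qquad|f|_*^2\leq\mathcal V^{\frac{n+2}{n+1}},\qquad|f|_*^2\to Y_*^{n+2}.
\]
The Cauchy--Schwarz inequality for the positive operator $L_{h^\delta}$ gives
\[
\int fv^\delta\,dV_h\geq\frac{\big(\int fW\,dV_h\big)^2}{E_{h^\delta}(W)\,\mathcal V^{\frac n{n+1}}}\geq|f|_*^2\Big(\frac1{E_{h^\delta}(W)}-O(\eps^{2n+2})\Big).
\]
By H\"older's inequality and conformal covariance, $E(V_{\nu,\xi_\nu})\leq|f|_*^2/\int fv\,dV_h$. Combining this with \eqref{compare} and Lemma \ref{model}, we arrive at
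\[
\frac1{E(V_{\nu,\xi_\nu})}\geq\frac1{Y_*}+\Big(c_\xi^2Y_*^{-n-2}\,\mass_\delta-C\delta^2+c\Lambda_\nu+o(1)\Big)\eps^{2n},
\]
where $C$ is independent of $\delta$.

If the limit chart is not flat, then $\Lambda_\nu\to\infty$, and any small $\delta$ makes the bracket positive for large $\nu$. If it is flat, then $\mass_\delta\to\mass>0$ by Theorem \ref{pmt}, because $M$ is not the sphere. Since $c_\xi$ is bounded below on $\mathcal B$, we can fix $\delta$ so small that the bracket is again positive for large $\nu$. This proves (iii). \qed

\begin{proof}[Proof of Corollary \ref{strict}]
If $Y(M)\leq0$, the inequality is trivial. Otherwise it follows from Proposition \ref{test}(iii), applied to any scale. A minimizer exists when $Y(M)<Y_*$ by \cite[Theorem 3.4]{JL1}, and on the sphere by \cite{JL2}.
\end{proof}

\appendix

\section{Proof of Theorem \ref{cc}}

For $w\in S_1^2(M)$ put
\[
A(w)=\sup\Big\{s^n\fint_{B(x,s)}|w|:\ x\in M,\ 0<s\leq\operatorname{diam}M\Big\}.
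\]
Let $\mathcal M$ be the maximal function of $|\nabla w|$. Jerison's Poincar\'e inequality \cite{J} and a telescoping sum give $|w|\leq Cs\mathcal M+A(w)s^{-n}$ almost everywhere. We optimize in $s$, as in Hedberg's proof of the Sobolev inequality, and use the maximal theorem in $L^2$. The result is
\begin{equation}\label{refined}
\|w\|_{L^{p+1}}\leq CA(w)^{\frac1{n+1}}\|w\|^{\frac n{n+1}}+CA(w).
\end{equation}

We pass to subsequences freely. The weak limit $u_\infty\geq0$ of $u_\nu$ solves $Lu_\infty=u_\infty^p$. By the regularity theory and the maximum principle in \cite{JL1}, it is smooth, and it is either zero or positive.

Suppose that we have found $m\geq0$ orthogonal scales at which $u_\nu$ has the profiles $U_{\xi_1},\dots,U_{\xi_m}$. Put
\[
w_\nu=u_\nu-u_\infty-\sum_{k=1}^mV^k_{\nu,\xi_k}.
\]
By Proposition \ref{test}(i),(ii), this sequence is bounded in $S_1^2(M)$, and its weak limit and its profiles at these $m$ scales vanish.

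If $w_\nu$ does not tend to zero in $L^{p+1}$, then \eqref{refined} provides balls with
\[
\eps_\nu^n\fint_{B(x_\nu,\eps_\nu)}|w_\nu|\geq c .
\]
Weak limits and profiles are attained strongly in $L^1_{\rm loc}$. It follows that $\eps_\nu\to0$, that the scale $(x_\nu,\eps_\nu)$ is orthogonal to the previous ones, and that $w_\nu$ has a nonzero profile there. By Proposition \ref{test}(i), this is also the profile of $u_\nu$. So it is a nonzero nonnegative solution of $L_\HH v=v^p$ of finite energy, and hence a bubble. We have thus increased $m$ by one.

By \eqref{bessel}, $mY_*^{n+1}\leq\sup\|u_\nu\|^2$. So the process stops, and then $w_\nu\to0$ in $L^{p+1}$. The functions $u_\nu^p$, $u_\infty^p$ and $LV^k_{\nu,\xi_k}$ are bounded in $L^{(p+1)/p}$. Therefore
\[
\|w_\nu\|^2=I'(u_\nu)w_\nu+\int_M\Big(u_\nu^p-u_\infty^p-\sum_kLV^k_{\nu,\xi_k}\Big)w_\nu\to0 .
\]
Finally, $I(V^k_{\nu,\xi_k})\to I_*$ by dominated convergence, and all cross terms tend to zero by \eqref{orth} and Proposition \ref{test}(i). Hence $I_\infty=I(u_\infty)+mI_*$. \qed

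\begin{thebibliography}{99}

\bibitem{ACMY} C. Afeltra, J. H. Cheng, A. Malchiodi and P. Yang, On the variation of the Einstein--Hilbert action in pseudohermitian geometry (with an appendix by X. Wang). \textit{J. Reine Angew. Math.} (2024); arXiv:2306.07523.

\bibitem{AHP} C. Afeltra, P. T. Ho and A. Pinamonti, A non-convergence phenomenon for the CR Yamabe flow. arXiv:2606.27164.

\bibitem{BC} A. Bahri and J. M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain. \textit{Comm. Pure Appl. Math.} \textbf{41} (1988), 253--294.

\bibitem{BdM} L. Boutet de Monvel, Int\'egration des \'equations de Cauchy--Riemann induites formelles. \textit{S\'eminaire Goulaouic--Lions--Schwartz} 1974--1975, Exp. 9.

\bibitem{BB} M. Bramanti and L. Brandolini, Schauder estimates for parabolic nondivergence operators of H\"ormander type. \textit{J. Differential Equations} \textbf{234} (2007), 177--245.

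\bibitem{B1} S. Brendle, Convergence of the Yamabe flow for arbitrary initial energy. \textit{J. Differential Geom.} \textbf{69} (2005), 217--278.

\bibitem{B2} S. Brendle, Convergence of the Yamabe flow in dimension 6 and higher. \textit{Invent. Math.} \textbf{170} (2007), 541--576.

\bibitem{Cap} A. \v Cap, Infinitesimal automorphisms and deformations of parabolic geometries. \textit{J. Eur. Math. Soc.} \textbf{10} (2008), 415--437.

\bibitem{CT} J. S. Case and Y. Takeuchi, Non-homothetic complete periodic contact forms with constant Tanaka--Webster scalar curvature. arXiv:2602.03241.

\bibitem{C} J. H. Cheng, Positive mass theorem and the Yamabe equation on CR manifolds. arXiv:2606.19801.

\bibitem{CC} J. H. Cheng and H. L. Chiu, Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds. \textit{Adv. Math.} \textbf{404} (2022), 108446.

\bibitem{CCY} J. H. Cheng, H. L. Chiu and P. Yang, Uniformization of spherical CR manifolds. \textit{Adv. Math.} \textbf{255} (2014), 182--216.

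\bibitem{CMY} J. H. Cheng, A. Malchiodi and P. Yang, A positive mass theorem in three dimensional Cauchy--Riemann geometry. \textit{Adv. Math.} \textbf{308} (2017), 276--347.

\bibitem{CM} S. S. Chern and J. K. Moser, Real hypersurfaces in complex manifolds. \textit{Acta Math.} \textbf{133} (1974), 219--271.

\bibitem{Chow} B. Chow, The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature. \textit{Comm. Pure Appl. Math.} \textbf{45} (1992), 1003--1014.

\bibitem{F} G. B. Folland, The tangential Cauchy--Riemann complex on spheres. \textit{Trans. Amer. Math. Soc.} \textbf{171} (1972), 83--133.

\bibitem{FK} G. B. Folland and J. J. Kohn, \textit{The Neumann problem for the Cauchy--Riemann complex}. Ann. of Math. Studies \textbf{75}, Princeton University Press, 1972.

\bibitem{FS} G. B. Folland and E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group. \textit{Comm. Pure Appl. Math.} \textbf{27} (1974), 429--522.

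\bibitem{G} N. Gamara, The CR Yamabe conjecture: the case $n=1$. \textit{J. Eur. Math. Soc.} \textbf{3} (2001), 105--137.

\bibitem{GY} N. Gamara and R. Yacoub, CR Yamabe conjecture: the conformally flat case. \textit{Pacific J. Math.} \textbf{201} (2001), 121--175.

\bibitem{GR} H. Grauert and O. Riemenschneider, Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen. \textit{Invent. Math.} \textbf{11} (1970), 263--292.

\bibitem{HL} F. R. Harvey and H. B. Lawson, On boundaries of complex analytic varieties, I. \textit{Ann. of Math. (2)} \textbf{102} (1975), 223--290.

\bibitem{Ho} P. T. Ho, The long time existence and convergence of the CR Yamabe flow. \textit{Commun. Contemp. Math.} \textbf{14} (2012), 50 pp.

\bibitem{HSW} P. T. Ho, W. Sheng and K. Wang, Convergence of the CR Yamabe flow. \textit{Math. Ann.} \textbf{373} (2019), 743--830; arXiv:1712.06733.

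\bibitem{J} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition. \textit{Duke Math. J.} \textbf{53} (1986), 503--523.

\bibitem{JL1} D. Jerison and J. M. Lee, The Yamabe problem on CR manifolds. \textit{J. Differential Geom.} \textbf{25} (1987), 167--197.

\bibitem{JL2} D. Jerison and J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem. \textit{J. Amer. Math. Soc.} \textbf{1} (1988), 1--13.

\bibitem{JL3} D. Jerison and J. M. Lee, Intrinsic CR normal coordinates and the CR Yamabe problem. \textit{J. Differential Geom.} \textbf{29} (1989), 303--343.

\bibitem{Lee} J. M. Lee, Pseudo-Einstein structures on CR manifolds. \textit{Amer. J. Math.} \textbf{110} (1988), 157--178.

\bibitem{LP} J. M. Lee and T. H. Parker, The Yamabe problem. \textit{Bull. Amer. Math. Soc. (N.S.)} \textbf{17} (1987), 37--91.

\bibitem{Lem} L. Lempert, Algebraic approximations in analytic geometry. \textit{Invent. Math.} \textbf{121} (1995), 335--353.

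\bibitem{R} M. Rumin, Formes diff\'erentielles sur les vari\'et\'es de contact. \textit{J. Differential Geom.} \textbf{39} (1994), 281--330.

\bibitem{SC} A. S\'anchez-Calle, Fundamental solutions and geometry of the sum of squares of vector fields. \textit{Invent. Math.} \textbf{78} (1984), 143--160.

\bibitem{Sch} R. Schoen, On the conformal and CR automorphism groups. \textit{Geom. Funct. Anal.} \textbf{5} (1995), 464--481.

\bibitem{SS} H. Schwetlick and M. Struwe, Convergence of the Yamabe flow for ``large'' energies. \textit{J. Reine Angew. Math.} \textbf{562} (2003), 59--100.

\bibitem{SW} W. Sheng and K. Wang, The exponential convergence of the CR Yamabe flow. \textit{Sci. China Math.} \textbf{63} (2020); arXiv:1807.08876.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \textit{Ann. of Math. (2)} \textbf{118} (1983), 525--571.

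\bibitem{St} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities. \textit{Math. Z.} \textbf{187} (1984), 511--517.

\bibitem{T} Y. Takeuchi, Nonnegativity of the CR Paneitz operator for embeddable CR manifolds. \textit{Duke Math. J.} \textbf{169} (2020), 3417--3438.

\bibitem{Ye} R. Ye, Global existence and convergence of Yamabe flow. \textit{J. Differential Geom.} \textbf{39} (1994), 35--50.

\bibitem{Z} Y. Zhang, \textit{The contact Yamabe flow}. Ph.D. thesis, University of Hanover, 2006.

\end{thebibliography}

\end{document}
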